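\documentclass{amsart}
\usepackage{amssymb}
\def\S{\mathbb{S}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{q.e.d.}

\begin{document}

\title[Hamiltonian stable surfaces of large genus]{Hamiltonian stable minimal Lagrangian surfaces \\ of every large nonorientable genus in \\ the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


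\begin{abstract}
We show that, with at most finitely many exceptions, every compact nonorientable surface admits a Hamiltonian stable minimal Lagrangian immersion in the complex projective plane $\C\P^2$. As a consequence, every $\C\P^n$, $n\geq2$, contains compact immersed Hamiltonian stable minimal Lagrangian submanifolds which are not homogeneous, and they have infinitely many topological types. We also obtain special Lagrangian cones in $\C^3$, with immersed links, whose stability index is bounded and whose density is unbounded.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Lawson and Simons [LS], the volume of a compact minimal Lagrangian submanifold of $\C\P^n$ can always be decreased. Oh [O] observed that the second variation may nevertheless be nonnegative on Hamiltonian deformations, and called such submanifolds {\em Hamiltonian stable}. The first examples are the real projective space $\R\P^n$ and the Clifford torus. Amarzaya and Ohnita [AO] found others with parallel second fundamental form, and Wang [W] asked whether a short list of homogeneous examples and their products exhausts the class. Bedulli and Gori [BG] proved the Hamiltonian stability of an orbit in $\C\P^3$ whose second fundamental form is not parallel. To our knowledge, all the compact examples in $\C\P^n$ found until now are homogeneous.

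For surfaces the known results point to rigidity. Urbano proved in [U1] that the only Hamiltonian stable minimal Lagrangian torus of $\C\P^2$ is the Clifford torus. In [U2] he showed that no Hamiltonian stable examples other than this torus and $\R\P^2$ exist among immersed orientable surfaces of genus $g\leq4$ and immersed nonorientable surfaces with Euler characteristic $\chi\geq-1$. This raises the question of whether the restrictions on the topology are needed. Recently Luo, Ma and Yin [LMY] characterized the Clifford torus as the only embedded minimal Lagrangian torus. Immersed minimal Lagrangian surfaces of higher genus have been constructed by Haskins and Kapouleas [HK] and by Heller, Ouyang and Pedit [HOP].

In this paper we show that, in the nonorientable case, rigidity holds only for finitely many topological types. We prove the following results:

\begin{quote}
{\em Every compact nonorientable surface with sufficiently negative Euler characteristic admits a Hamiltonian stable minimal Lagrangian immersion in $\C\P^2$. As $\chi\to-\infty$, the areas of these surfaces tend to infinity and they become equidistributed in $\C\P^2$.}
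\end{quote}
\begin{quote}
{\em For every $n\geq2$ there are compact Hamiltonian stable minimal Lagrangian submanifolds immersed in $\C\P^n$ with arbitrarily large first Betti number. In particular, Hamiltonian stability does not imply homogeneity.}
\end{quote}
\begin{quote}
{\em There are special Lagrangian cones in $\C^3$, with compact connected immersed links, which have stability index at most $32$ and arbitrarily large density and genus.}
\end{quote}
The last statement contrasts with the case of cones over tori, where Haskins [H] showed that the stability index controls the complexity of the cone. We do not claim that any of our immersions is an embedding. For orientable surfaces of large genus we obtain Hamiltonian index at most $20$, and we do not address their stability.

All these results come from one sequence of special Legendrian surfaces of $\S^5$, whose Laplace spectra converge to the spectrum of one half of the sub-Laplacian of $\S^5$ (Theorem 3.1). To build it we spread a large number of great spheres over $\S^5$ and join them by small necks, following a random pattern (section 4). The necks are so numerous that a function with bounded energy on the surface is close to a function on $\S^5$ (section 5). The resulting spectral gap allows us to perturb the surface to a minimal one (section 6), and it also proves the stability.

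Several ingredients have precedents. The neck is Lawlor's [La]. Legendrian necks of this kind appear in [HK], and Butscher [B] used them to join great spheres into symmetric contact stationary submanifolds. The approximation of a measure preserving map by a permutation of small cells is due to Lax [Lx]. The principle that logarithmically many random generators produce a spectral gap goes back to Alon and Roichman [AR], and the spectral effect of many small holes with large total capacity to work such as that of Rauch and Taylor [RT]. Song [S] has used random permutations, in a different way, to construct minimal surfaces in spheres of large dimension.

\section{Preliminaries}

Let $\C\P^n$ have constant holomorphic sectional curvature $4$, so that the Hopf projection $\Pi:\S^{2n+1}\rightarrow\C\P^n$ is a Riemannian submersion. Compact manifolds have no boundary. We write $\Delta=\hbox{div}\,\nabla$, and $0=\lambda_0\leq\lambda_1\leq\cdots$ for the eigenvalues of $-\Delta$ on functions, repeated according to multiplicity.

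By [O], {\em a compact connected minimal Lagrangian submanifold immersed in $\C\P^n$ is Hamiltonian stable if and only if $\lambda_1\geq2(n+1)$}. For a surface $\Sigma$, the {\em Hamiltonian index} $\Ind_0(\Sigma)$ is the number of eigenvalues in $(0,6)$. If $\Sigma$ is nonorientable and $\tilde\Sigma$ is its orientable double covering, the Morse index of $\Sigma$ for arbitrary variations is ([U2], (2.2) and (2.4))
\begin{equation}\label{index}
\Ind(\Sigma)=\beta_1(\Sigma)+\Ind_0(\tilde\Sigma),
\end{equation}
where $\beta_1$ is the first Betti number.

On $\C^3$, with basis $e_0,e_1,e_2$, we put $Z\cdot W=\sum Z_jW_j$ and $(Z,W)=Z\cdot\overline W$. An immersion $F:S\rightarrow\S^5$ of a surface is {\em Legendrian} if $(dF,F)=0$. Then $\Pi\circ F$ is a Lagrangian immersion with the same induced metric $\langle,\rangle$, and it is minimal if and only if $F$ is. The Gauss formula reads
\begin{equation}\label{gauss}
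(\nabla dF)(v,w)=-\langle v,w\rangle F+i\,dF(B(v,w)),
\end{equation}
where $\langle B(\cdot,\cdot),\cdot\rangle$ is totally symmetric. If $v_1,v_2$ is an orthonormal tangent basis, then $F,dF(v_1),dF(v_2)$ is a unitary basis of $\C^3$. Writing its determinant as $\pm e^{i\theta}$ defines the {\em phase} $\theta$ modulo $\pi$. From (\ref{gauss}),
\begin{equation}\label{lapF}
\Delta F=-2F+i\,dF(\nabla\theta).
\end{equation}
So $F$ is minimal if $\theta$ is constant. It is {\em special Legendrian} if $\theta=0$, and this means that the cone over it is special Lagrangian. Our phases will always be close to $0$. We then regard $\theta$ as a small real function, and we orient $S$ by the bases for which the sign above is $+$. The group $\Z_6$ of sixth roots of unity acts on $\S^5$ preserving phases. An element $\mu\in\Z_6$ preserves these orientations if $\mu^3=1$ and reverses them otherwise.

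For a Hermitian matrix $A$ let $f_A(Z)=(AZ,Z)$. We use the same letter for a function on $\S^5$ and its composition with $F$. If $F$ is minimal and $A$ is traceless, (\ref{lapF}) gives $\Delta f_A+6f_A=0$. For any Legendrian immersion of a compact surface and any Hermitian $A$, integration by parts shows that $\int_S(A\Delta F,F)$ is real. By (\ref{lapF}) this says that
\begin{equation}\label{balance}
\int_S\langle\nabla\theta,\nabla f_A\rangle=0.
\end{equation}

Legendrian immersions can be deformed by an explicit formula. We write $B_\xi=B(\xi,\cdot)$.

\begin{lemma}\label{deform}
Let $F:S\rightarrow\S^5$ be a Legendrian immersion with phase $\theta$, $u$ a function and $\xi$ a vector field on $S$. The map $F'=e^{2iu}(F+i\,dF(\xi))/\sqrt{1+|\xi|^2}$ satisfies $(dF',F')=0$ if and only if
\begin{equation}\label{xi}
\xi-\tfrac12B(\xi,\xi)=(1+|\xi|^2)\nabla u.
\end{equation}
If moreover $\xi$, $B_\xi$ and $\nabla\xi$ are small, then $F'$ is an immersion with phase
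\begin{equation}\label{phase}
\theta'=\theta+6u+\arg\det(I-B_\xi-\xi\otimes\xi+i\nabla\xi).
\end{equation}
\end{lemma}

\begin{proof}
Let $W=F+i\,dF(\xi)$. Then $|W|^2=1+|\xi|^2$ and, by (\ref{gauss}),
\begin{equation}\label{dW}
dW(v)=-i\langle v,\xi\rangle F+dF(v-B_\xi v)+i\,dF(\nabla_v\xi).
\end{equation}
Hence $\hbox{Im}\,(dW(v),W)=\langle-2\xi+B(\xi,\xi),v\rangle$, which gives (\ref{xi}). In the basis $F,dF(v_1),dF(v_2)$, the vectors $W,dW(v_1),dW(v_2)$ are the columns of
\[
\begin{pmatrix}1&-i\xi^t\\ i\xi&I-B_\xi+i\nabla\xi\end{pmatrix}.
\]
The determinant of this matrix is the one in (\ref{phase}). Passing from $W$ to $F'$ multiplies it by $e^{6iu}$ and by a positive function.
\end{proof}

When $(1+|B|)|\nabla u|$ is small, the algebraic equation (\ref{xi}) has a unique small solution $\xi$, and we denote $F'$ by $F_u$. Its phase is
\begin{equation}\label{Q}
\theta_u=\theta+(\Delta+6)u+Q(u),
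\end{equation}
where $Q(u)$ depends on $u$ only through $\nabla u$ and $\nabla^2u$, and vanishes to second order with them.

Let $\S^2=\S^5\cap\R^3$, which has $B=0$ and $\theta=0$. A point near $\S^2$ is uniquely written as $Z=e^{2iu}(y+i\xi)/\sqrt{1+|\xi|^2}$, with $y\in\S^2$ and small $\xi\in T_y\S^2$, $u\in\R$. Here
\begin{equation}\label{potential}
u=\tfrac14\arg(Z\cdot Z).
\end{equation}
By Lemma \ref{deform}, a Legendrian surface near $\S^2$ on which $y$ is a diffeomorphism onto an open subset of $\S^2$ is the deformation of that subset by the function $u$. We call it the {\em graph} of $u$.

Finally, for a function $f$ on $\S^5$, let $\cL f$ be $-\frac12$ times the trace of the Hessian of $f$ on the horizontal spaces of $\Pi$. That is, $\cL=-\frac12(\Delta_{\S^5}-T^2)$, where $T$ is the vector field $iZ$. The space $L^2(\S^5,\C)$ is the orthogonal sum of the spaces $\cH^{p,q}$ of harmonic polynomials of bidegree $(p,q)$ (see [R], Chapter 12), and
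\[
\cL=2(pq+p+q)\ \hbox{ on }\cH^{p,q},\qquad\dim\cH^{p,q}=\tfrac12(p+1)(q+1)(p+q+2).
\]
For a subgroup $\Gamma\subset\Z_6$, let $\mu_0(\Gamma)\leq\mu_1(\Gamma)\leq\cdots$ be the eigenvalues of $\cL$ on $\Gamma$-invariant functions. They correspond to the pairs with $p-q$ divisible by $|\Gamma|$. With multiplicities in brackets, the lists begin as follows:
\begin{equation}\label{lists}
\begin{array}{ll}
\Gamma=\{1\}:&0\,[1],\quad2\,[6],\quad4\,[12],\quad6\,[28],\quad8,\ \dots\\
\Gamma=\Z_3:&0\,[1],\quad6\,[28],\quad12,\ \dots\\
\Gamma=\Z_6:&0\,[1],\quad6\,[8],\quad12,\ \dots
\end{array}
\end{equation}
The first nine real eigenfunctions in the last line span $\cV=\{f_A\,|\,A\hbox{ Hermitian}\}$.

\section{Proof of the results}

We first state the existence theorem, which is proved in sections 4, 5 and 6, and deduce the other results from it.

\begin{theorem}\label{leg}
For every sufficiently large integer $k$ there exist a compact connected surface $S_k$ with $\chi(S_k)=-6k$, a free action of $\Z_6$ on $S_k$ and an equivariant special Legendrian immersion $F_k:S_k\rightarrow\S^5$ such that, as $k\to\infty$,
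\begin{enumerate}
\item $\Area(S_k)\to\infty$, and the images under $F_k$ of the normalized area measures converge weakly to the uniform probability measure of $\S^5$;
\item $\lambda_j(S_k/\Gamma)\to\mu_j(\Gamma)$ for every $j$ and every subgroup $\Gamma\subset\Z_6$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main}
For every sufficiently large integer $k$, the compact connected nonorientable surface $\Sigma_k$ with Euler characteristic $-k$ admits a Hamiltonian stable minimal Lagrangian immersion in $\C\P^2$. More precisely, the induced metric satisfies
\[
\lambda_1=\dots=\lambda_8=6<\lambda_9.
\]
As $k\to\infty$, we have $\lambda_9\to12$ and $\Area(\Sigma_k)\to\infty$, and the surfaces become equidistributed in $\C\P^2$.
\end{theorem}

\begin{proof}
Let $\Sigma_k=S_k/\Z_6$. It has Euler characteristic $-k$, and it is nonorientable because $S_k$ is connected and $-1$ reverses its orientation. The map $\Pi\circ F_k$ descends to a minimal Lagrangian immersion of $\Sigma_k$. The functions $f_A$ with $A$ traceless descend to eigenfunctions with eigenvalue exactly $6$. By part (1) of Theorem \ref{leg}, they span a space of dimension $8$ when $k$ is large. By part (2) and (\ref{lists}), $\lambda_9\to12$. So these functions account for all of $\lambda_1,\dots,\lambda_8$, and $\Sigma_k$ is Hamiltonian stable. The remaining assertions follow from part (1).
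\end{proof}

In particular, the only Hamiltonian Jacobi fields of $\Sigma_k$ are those induced by the isometries of $\C\P^2$.

\begin{corollary}
For large $k$ we have $\beta_1(\Sigma_k)\leq\Ind(\Sigma_k)\leq\beta_1(\Sigma_k)+20$. Moreover, every compact orientable surface of sufficiently large genus admits a minimal Lagrangian immersion in $\C\P^2$ with Hamiltonian index at most $20$.
\end{corollary}

\begin{proof}
The orientable double covering of $\Sigma_k$ is $S_k/\Z_3$, and its genus is $k+1$. By (\ref{lists}) it has $\lambda_{29}>6$ for large $k$, and at least eight of $\lambda_1,\dots,\lambda_{28}$ are equal to $6$. Hence $\Ind_0(S_k/\Z_3)\leq20$. Now use (\ref{index}).
\end{proof}

\begin{corollary}
For every $n\geq2$ and every sufficiently large $k$ there is a compact connected Hamiltonian stable minimal Lagrangian submanifold $L$ immersed in $\C\P^n$ with $\beta_1(L)\geq k+1$. It is not homogeneous if $k\geq n$.
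\end{corollary}

\begin{proof}
For $n=2$ take $L=\Sigma_k$. Let $n\geq3$. The six real coordinates of $F_k$ are independent eigenfunctions with eigenvalue $2$, and $\lambda_7(S_k)\to4$. Hence $\lambda_1(S_k)=2$ for large $k$.

Let $\hat L=((S_k\times\S^1)/\Z_6)\times(\S^1)^{n-2}$, where $\mu(s,e^{it})=(\mu s,\mu^{-1}e^{it})$, and define $\Psi:\hat L\rightarrow\S^{2n+1}$ by
\[
\Psi=(n+1)^{-1/2}\big(\sqrt3\,e^{it}F_k(s),e^{it_1},\dots,e^{it_{n-2}}\big).
\]
This is a Lagrangian immersion in $\C^{n+1}$, with metric $(3\langle,\rangle+3dt^2+\sum dt_j^2)/(n+1)$. As $\Delta\Psi=-(n+1)\Psi$, it is minimal in the sphere. The simultaneous translation of $t$ and the $t_j$ is a free circle action, which corresponds to the Hopf action. So $L=\hat L/\S^1$ is a minimal Lagrangian submanifold of $\C\P^n$. Since the orbits are geodesics, the spectrum of $L$ is that of $\hat L$ on invariant functions. A basis of invariant eigenfunctions consists of products $u(s)e^{i(mt+\sum m_jt_j)}$, where $m,m_j$ are integers and
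\[
m+\textstyle\sum m_j=0,\qquad u(\mu s)=\mu^mu(s),\qquad\Delta u+\lambda u=0.
\]
The eigenvalue of such a product is $(n+1)\Lambda$, with $\Lambda=(\lambda+m^2)/3+\sum m_j^2$. If $\sum m_j^2\geq2$, then $\Lambda\geq2$. If $\sum m_j^2=1$, then $m=\pm1$, so $u$ is not constant, $\lambda\geq2$ and $\Lambda\geq2$. If all the $m_j$ vanish, then $m=0$ and $u$ is a function on $\Sigma_k$, so either $u$ is constant or $\Lambda=\lambda/3\geq2$. Therefore $L$ is Hamiltonian stable.

As $L$ is a torus bundle over $\Sigma_k$, we have $\beta_1(L)\geq\beta_1(\Sigma_k)=k+1$. On a compact connected homogeneous manifold a harmonic $1$-form is determined by its value at one point, so $\beta_1\leq n$ in that case.
\end{proof}

For a special Lagrangian cone in $\C^3$ whose link is connected and has genus at least $2$, the {\em stability index} of Joyce [J] is the number of eigenvalues of the link in $[0,6]$, minus $15$. We use the same definition for immersed links.

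\begin{corollary}
For large $k$, the cone over $F_k$ has stability index between $12$ and $32$. Its link has genus $3k+1$, and its density at the vertex tends to infinity with $k$.
\end{corollary}

\begin{proof}
By (\ref{lists}), $\lambda_{18}(S_k)<6<\lambda_{47}(S_k)$ for large $k$. The eigenvalue $6$ has multiplicity at least $8$. So the number of eigenvalues in $[0,6]$ is between $27$ and $47$. The density is $\Area(S_k)/4\pi$.
\end{proof}

\section{Legendrian surfaces with small phase}

From now on $k$ is large and
\begin{gather*}
\e=k^{-1/25},\qquad\ell=\log(1/\e),\qquad D=\lceil\ell^5\rceil,\qquad c=\e^2/\sqrt2,\\
r_0=\e^{2/3},\qquad\delta=\e^{1/3},\qquad r_1=\e^{1/6}.
\end{gather*}
The necks will have size $\e$ and will be attached at radius $r_0$. On each sphere they will come in pairs at distance $\delta$, and the effect of a pair will be cut off at radius $r_1$.

Constants $C$ do not depend on $k$. Each region below has a local length scale $\rho$. In this section $f=O(\eta)$ means that $|\nabla^jf|\leq C_j\eta\rho^{-j}$ for all $j\geq0$. We use the groups $G=SU(3)$ and $K=SO(3)$, and the stabilizers $H\cong SU(2)$ and $M\cong SO(2)$ of $e_0$ in them. They carry their Haar probability measures and bi-invariant metrics.

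\subsection*{The neck}
Let $\zeta=e^{i\pi/4}$, $\beta=-c(1+2\log(\delta/\e))$, and consider the elements of $G$
\[
h=\diag(1,\zeta,\bar\zeta),\qquad b=\diag(e^{i\beta},e^{-i\beta/2},e^{-i\beta/2}),\qquad\sigma=b^2h.
\]
Note that $h\in H$ and that $b$ commutes with $H$. For $\varphi\in\R/2\pi\Z$ and $\rho=\e e^{|t|}\leq8r_0$, we define
\begin{align*}
z(t,\varphi)&=\e\big((e^t+\zeta e^{-t})\cos\varphi,\ (e^t-\bar\zeta e^{-t})\sin\varphi\big)\in\C^2,\\
\cN(t,\varphi)&=e^{2ict}\,b\,\big(\sqrt{1-|z|^2},\,z\big)\in\S^5.
\end{align*}
Let $r$ be the distance to $e_0$ in $\S^2$.

\begin{lemma}\label{neck}
$\cN$ is a Legendrian immersion with phase $O(\rho^2+\e^2\ell)$. Its metric is uniformly equivalent to $\rho^2(dt^2+d\varphi^2)$, and its partial derivatives of order $j\geq1$ are bounded by $C_j\rho$.

If $\gamma\in G$ is within $C\e^3$ of the identity, then over the annulus $r_0/2\leq r\leq4r_0$ the end $t>0$ of $\gamma\cN$ and the end $t<0$ of $\gamma\sigma^{-1}\cN$ are respectively the graphs of functions
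\[
c\log(r/\delta)+O(\e^{8/3})\qquad\hbox{and}\qquad-c\log(r/\delta)+O(\e^{8/3}).
\]
\end{lemma}

\begin{proof}
A direct computation gives
\begin{gather*}
\hbox{Im}\,(\bar z\cdot dz)=-2c\,dt,\qquad\hbox{Re}\,(\bar z_t\cdot z_\varphi)=0,\\
|z_t|^2=|z_\varphi|^2=\det(z_t,z_\varphi)=\e^2(2\cosh2t-\sqrt2\cos2\varphi).
\end{gather*}
The first identity says that $(d\cN,\cN)=0$. The others give the assertion on the metric, and the bounds on the derivatives are clear. As $\det(\cN,\cN_t,\cN_\varphi)=e^{6ict}(\det(z_t,z_\varphi)+O(\rho^4))$, the phase is $6ct+O(\rho^2)$.

On the region $t>0$, $r_0/4\leq\rho\leq8r_0$, we have
\begin{equation}\label{end}
\gamma\cN=(\sqrt{1-\rho^2},\rho\cos\varphi,\rho\sin\varphi)+O(\e^{4/3}).
\end{equation}
So this region is a graph over a domain containing the annulus, and $r=\rho(1+O(\e^{2/3}))$. Also $z\cdot z-|z|^2=2ic+O(\e^2e^{-2t})=2ic+O(\e^{8/3})$, and hence
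\[
\cN\cdot\cN=e^{4ict+2i\beta}(1-|z|^2+e^{-3i\beta}z\cdot z)=e^{4ict+2i\beta}(1+2ic+O(\e^{8/3})).
\]
Applying $\gamma$ changes this product by $O(\e^3)$. By (\ref{potential}), the function defining the graph is
\[
ct+\beta/2+c/2+O(\e^{8/3})=c\log(\rho/\delta)+O(\e^{8/3})=c\log(r/\delta)+O(\e^{8/3}).
\]
For the other end, observe that $\sigma^{-1}\cN(t,\varphi)=\overline{\cN(-t,-\varphi)}$ and that conjugation changes the sign of (\ref{potential}).
\end{proof}

\subsection*{The spheres}
The integers $4D-1$ and $4D+3$ are coprime and $D^2/k\to0$. So we can write
\begin{equation}\label{k}
k=(4D-1)N_1+(4D+3)N_2
\end{equation}
with integers $N_1,N_2\geq k/(20D)\geq\e^{-24}$. Put $N=N_1+N_2$. We use the following case of a result of Gigante and Leopardi.

\medskip
{\sc Theorem A} [GL] {\em For every sufficiently large $m$, a compact connected Riemannian manifold of dimension $d$ has a partition into $m$ measurable sets of equal volume and of diameter at most $Cm^{-1/d}$, where $C$ depends only on the manifold.}
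\medskip

We apply it to the $8$-dimensional group $G/\Z_3$ with $m=N_1$ and $m=N_2$, and lift the sets to $G$. For $i=1,2$ we get a partition $X_i$ of $G$ into $3N_i$ cells of equal measure and diameter at most $C\e^3$, which $\Z_3$ permutes freely. (Two partitions are needed only in order to reach every large $k$.) Let $X$ be the disjoint union of $X_1$ and $X_2$. For $x\in X_i$ let $\psi_x$ be $N_i/N$ times the characteristic function of the cell $x$. Then
\[
\sum_{x\in X}\psi_x=1,\qquad\int_G\psi_x=\frac1{|X|},\qquad|X|=3N\leq3\e^{-25}.
\]
We choose points $g_x\in x$ with $g_{\mu x}=\mu g_x$ for $\mu\in\Z_3$. Our spheres are the $g_x\S^2$, $x\in X$. We regard them as disjoint surfaces, each one parametrized by $\S^2$.

For $s\in G$ consider the matrix
\[
T_s(x,x')=|X|\int_G\psi_x(g)\psi_{x'}(gs)\,dg.
\]
It is doubly stochastic and $\Z_3$-invariant, and $T_s(x,x')>0$ implies $\dist(g_xs,g_{x'})\leq C\e^3$. In particular, at most one term of $\sum_{\mu\in\Z_3}T_s(x,\mu x')$ is nonzero. These sums form a doubly stochastic matrix on $X/\Z_3$, which by the Birkhoff--von Neumann theorem is a convex combination of permutation matrices. The weights can be chosen to depend measurably on $s$, by fixing a triangulation of the polytope of doubly stochastic matrices without new vertices. Each permutation with positive weight has a unique equivariant lift $\pi$ to $X$ with $T_s(x,\pi x)>0$ for all $x$. We obtain a random $\Z_3$-equivariant permutation $\pi$ of $X$ such that
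\begin{equation}\label{perm}
\hbox{Prob}(\pi x=x')=T_s(x,x'),\qquad\dist(g_xs,g_{\pi x})\leq C\e^3.
\end{equation}
We say that $\pi$ {\em follows} $s$. The same construction can be made with $X_2$ alone.

Fix $\tau\in K$ with $\dist(e_0,\tau e_0)=\delta$. Independently for $j=1,\dots,D+1$, we choose two independent uniformly distributed elements $a_j,a_j'\in K$, and then random permutations $\pi_j$ and $\pi_j'$ which follow respectively
\[
a_j\sigma(a_j')^{-1}\qquad\hbox{and}\qquad a_j'\tau\sigma(a_j\tau)^{-1}.
\]
These are permutations of $X$ if $j\leq D$, and of $X_2$ if $j=D+1$. With probability at least $1-CD^2r_1^2$, which tends to $1$,
\begin{equation}\label{sep}
\hbox{the points }\pm a_je_0,\ \pm a_j'e_0\hbox{ are at mutual distances at least }10r_1.
\end{equation}
We assume this. One more condition on the choices will be imposed in Lemma \ref{random}.

\subsection*{The surface}
On each sphere we mark the following ordered pairs $(y^+,y^-)$ of {\em poles}:
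\[
\pm(a_je_0,\,a_j\tau e_0),\qquad\pm(a_j'\tau e_0,\,a_j'e_0).
\]
Here $j\leq D$ if $x\in X_1$, and $j\leq D+1$ if $x\in X_2$. Fix a smooth function $\chi_0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a pair of poles, let $r^\pm$ be the distance to $y^\pm$. Let $w$ be the sum, over all the pairs on the sphere, of the functions
\[
c\,\chi_0(r^+/r_1)\log(r^+/r^-).
\]
Their supports are disjoint by (\ref{sep}), and $w$ is even. Where $r^\pm$ is comparable to $r_0$,
\begin{equation}\label{w}
w=\pm c\log(r^\pm/\delta)+O(\e^{7/3}).
\end{equation}
We replace $g_x\S^2$ by the image under $g_x$ of the graph of $w$ over the complement of the discs of radius $r_0$ centered at the poles.

For each $x$ and each index $j$ used on it, let $(a,x',a')$ be either $(a_j,\pi_jx,a_j')$ or $(a_j'\tau,\pi_j'x,a_j\tau)$. By (\ref{perm}),
\[
g_xa\,\cN=g_{x'}a'\,\gamma\sigma^{-1}\cN
\]
with $\gamma$ within $C\e^3$ of the identity. By Lemma \ref{neck}, one end of this neck is a graph over an annulus around the positive pole $ae_0$ of the sphere $x$. The other end is a graph over an annulus around the negative pole $a'e_0$ of the sphere $x'$. At each end, by (\ref{w}), the function $w'$ which defines the graph satisfies $w'-w=O(\e^{7/3})$. We attach the neck by using the graph of $w+\chi_0(r/r_0)(w'-w)$ on $r_0\leq r\leq2r_0$, where $r$ is the distance to the pole. In the same way we attach the neck $-g_xa\,\cN$ at the antipodal poles.

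Every pole is used exactly once. We obtain a smooth Legendrian immersion $F:S\rightarrow\S^5$ of a compact surface. The group $\Z_3$ permutes the spheres and $-1$ acts antipodally on each of them. This defines an action of $\Z_6$ on $S$ for which $F$ is equivariant, and which is therefore free. A sphere has $8D$ or $8(D+1)$ poles, so by (\ref{k})
\[
\chi(S)=3N_1(2-8D)+3N_2(2-8(D+1))=-6k.
\]

Let $\rho$ be $\e e^{|t|}$ on the necks, and the distance to the nearest pole on the graphs. Then $\e\leq\rho\leq\pi$. The derivatives of order $j\geq1$ of the functions defining the graphs are bounded by $C_j\e^2\rho^{-j}$. Together with Lemma \ref{neck}, this shows that $F$ has uniformly bounded geometry at the scale $\rho$. Precisely, $|\nabla^jB|\leq C_j\rho^{-1-j}$, and there is a constant $c_0>0$ with the following property. On the ball of radius $2c_0\rho(s)$ centered at any $s\in S$, the function $\rho$ is comparable to $\rho(s)$, and there are coordinates in which the metric $\rho(s)^{-2}\langle,\rangle$ is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives.

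\begin{proposition}\label{error}
The phase of $F$ satisfies $\theta=O(\e^{13/6}\rho^{-2})$.
\end{proposition}

\begin{proof}
On the necks this follows from Lemma \ref{neck}, as $r_0^4+\e^2\ell r_0^2\leq C\e^{8/3}$. On the graphs we use (\ref{Q}) for $\S^2$. The nonlinear term is $O(\e^4\rho^{-4})=O(\e^{8/3}\rho^{-2})$. The correction $\chi_0(r/r_0)(w'-w)$ contributes $O(\e^{7/3}\rho^{-2})$ to the linear term. It remains to estimate $(\Delta+6)w$. The function $\Delta\log r^\pm$ extends smoothly across $y^\pm$. So, where $r^+\leq r_1$, we have $(\Delta+6)w=O(\e^2\ell)=O(\e^{7/3}\ell\rho^{-2})$. Where $r_1\leq r^+\leq2r_1$, we have $w=O(\e^2\delta/r_1)=O(\e^{13/6})$. Elsewhere $w=0$.
\end{proof}

\section{The spectrum of the surfaces}

In this section and the next one {\em all integrals and all $L^p$ and Sobolev norms are taken with respect to measures normalized to have total mass $1$}. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|u\|=\|u\|_2$ and $\|u\|_{1,2}^2=\|u\|^2+\|\nabla u\|^2$. The symbol $o(1)$ denotes a quantity which tends to $0$ as $k\to\infty$, uniformly in the functions involved.

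We cut $S$ along the circles $t=0$ of all the necks, obtaining one piece for each $x\in X$. We identify this piece with $\S^2$ minus the discs of radius $\e$ centered at the poles, as follows. Where $\rho\geq r_0$ we use the projection of the graph. Where $\rho\leq r_0/2$ we send $(t,\varphi)$ to the point with polar coordinates $(\e e^{|t|},\pm\varphi)$ around the pole, the sign being that of the pole. By (\ref{end}) we can interpolate between the two maps, and the identification is uniformly bi-Lipschitz.

Given $u\in W^{1,2}(S)$, we extend its restriction to each piece harmonically to the discs. This gives functions $U_x$ on $\S^2$, that is, a function $U$ on $X\times\S^2$. By scaling, the $W^{1,2}$ norm of the extension to a disc is controlled by that of $u$ on the surrounding annulus $\e<r<2\e$. Hence
\begin{equation}\label{ext}
\|U\|_{1,2}\leq C\|u\|_{1,2}.
\end{equation}
Let $\overline U_x(y)$ be the mean of $U_x$ on the disc of radius $\e$ centered at $y$. At a pole it is the mean of $u(0,\varphi)$ with respect to $\varphi$, which is the same for both sides of the neck. In particular
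\begin{equation}\label{match}
\overline U_x(a_je_0)=\overline U_{\pi_jx}(a_j'e_0),\qquad x\in X,\quad1\leq j\leq D.
\end{equation}

To compare $U$ with functions on $\S^5$, let $\Omega=X\times G\times\S^2$, with the probability measure $\psi_x(g)\,dg\,dy$. We regard $L^2(X\times\S^2)$ isometrically as a subspace of $L^2(\Omega)$. Derivatives on $\Omega$ are taken in the variable $y\in\S^2$. The formula
\[
(Jf)(x,g,y)=f(gy)
\]
defines a linear isometry $J:L^2(\S^5)\rightarrow L^2(\Omega)$. Its adjoint is given by
\begin{equation}\label{adjoint}
(J^*W)(ge_0)=\int_H\int_K\widehat W(gh'a^{-1},ae_0)\,da\,dh',
\end{equation}
where $\widehat W(g,y)=\sum_x\psi_x(g)W(x,g,y)$. The next lemma is the main point of the construction.

\begin{lemma}\label{random}
For large $k$, the random choices of section 4 can be made so that (\ref{sep}) holds and every $U\in W^{1,2}(X\times\S^2)$ satisfying (\ref{match}) also satisfies
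\[
\|U-JJ^*U\|\leq C\ell^{-1/4}\|U\|_{1,2}.
\]
\end{lemma}

\begin{proof}
Consider the independent, identically distributed random quadratic forms
\[
Y_j(U)=\frac1{|X|}\sum_{x\in X}\big|\overline U_x(a_je_0)-\overline U_{\pi_jx}(a_j'e_0)\big|^2,\qquad1\leq j\leq D,
\]
and let $Y$ be their expectation. We first prove that, for every $U$,
\begin{equation}\label{mean}
Y(U)\geq\|\overline U-JJ^*\overline U\|^2.
\end{equation}
Put $W(g,y)=\sum_x\psi_x(g)\overline U_x(y)$ and $V(g)=\int_KW(ga^{-1},ae_0)\,da$. By (\ref{perm}),
\begin{align*}
Y(U)&=2\|\overline U\|^2-2\int_K\int_K\int_GW(g,ae_0)\,W(ga\sigma(a')^{-1},a'e_0)\,dg\,da\,da'\\
&=2\|\overline U\|^2-2\int_GV(g)V(g\sigma)\,dg.
\end{align*}
The function $V$ is invariant under right translations by $M$, and $\|V\|\leq\|\overline U\|$. Write $V=V_0+V_1$, where $V_0$ is the orthogonal projection of $V$ on the right $H$-invariant functions. By (\ref{adjoint}), $\|V_0\|=\|J^*\overline U\|$.

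The irreducible representations of $H$ which have a nonzero $M$-fixed vector are the spaces of spherical harmonics on the two-sphere $H/M$, and this vector is unique up to a factor. The element $h$ acts on $H/M$ as a rotation of angle $\pi/2$ about an axis orthogonal to the axis of $M$. So, in degree $\nu$, the matrix coefficient of $h$ on the unit $M$-fixed vector is the value at $0$ of the Legendre polynomial of degree $\nu$. For $\nu\geq1$ its modulus is at most $1/2$. Right translation by $b^2$ is unitary and commutes with $H$, so it preserves the $M$-invariant functions, the $H$-invariant functions and their orthogonal complements. As $\sigma=b^2h$, we conclude that
\[
\int_GV(g)V(g\sigma)\,dg\leq\|V_0\|^2+\tfrac12\|V_1\|^2.
\]
Therefore $Y(U)\geq2\|\overline U\|^2-\|V\|^2-\|V_0\|^2\geq\|\overline U\|^2-\|J^*\overline U\|^2$, which is (\ref{mean}).

Next we use the matrix Hoeffding inequality.

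\medskip
{\sc Theorem B} ([T], Theorem 1.3) {\em Let $A_1,\dots,A_D$ be independent random symmetric $m\times m$ matrices, with mean zero and operator norm at most $R$. Then the probability that $D^{-1}\sum A_j$ has operator norm at least $\eta$ is at most $2m\exp(-D\eta^2/(8R^2))$.}
\medskip

Let $\mathcal E$ be the space of those $U$ for which every $U_x$ is a sum of spherical harmonics of degree at most $\e^{-2}$, with the norm $\|\cdot\|_{1,2}$. Its dimension is at most $C\e^{-29}$. The Poincar\'e inequality on dyadic annuli, followed by the Cauchy--Schwarz inequality, gives the usual two-dimensional bound $|\overline U_x(y)|^2\leq C\ell\|U_x\|_{1,2}^2$. Hence $0\leq Y_j(U)\leq C\ell\|U\|^2_{1,2}$. We apply Theorem B to the forms $Y_j-Y$ on $\mathcal E$, with $R=C\ell$ and $\eta=\ell^{-1/2}$. Outside an event of probability at most $C\exp(29\ell-\ell^2/C)$, which tends to $0$, we get
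\begin{equation}\label{conc}
Y(U)\leq\frac1D\sum_{j=1}^DY_j(U)+\ell^{-1/2}\|U\|_{1,2}^2\qquad\hbox{for all }U\in\mathcal E.
\end{equation}
We fix choices for which (\ref{sep}) and (\ref{conc}) hold.

Finally, let $U$ satisfy (\ref{match}) and $\|U\|_{1,2}=1$, and let $U'$ be its orthogonal projection on $\mathcal E$. Then $\|U-U'\|\leq C\e^2$. The mean of a function on a disc of radius $\e$ is at most $C\e^{-1}$ times its norm in $L^2(\S^2)$. As $Y_j(U)=0$, it follows that $Y_j(U')\leq C\e^2$. By (\ref{mean}) and (\ref{conc}), the distance from $\overline{U'}$ to the image of $J$ is at most $C\ell^{-1/4}$. Since $\|\overline{U'}-U'\|\leq C\e$, the lemma follows.
\end{proof}

From now on $S$ is built with these choices. The next lemma expresses that a function on $\S^5$ which oscillates rapidly also does so along most of the spheres $g\S^2$. Let $E_\nu$ be the orthogonal projection of $L^2(\Omega)$ on the functions which, in the variable $y$, are sums of spherical harmonics of degree at most $\nu$. Let $\cP_d$ be the space of restrictions to $\S^5$ of real polynomials of degree at most $d$.

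\begin{lemma}\label{compact}
Given $\nu$ and $\eta>0$, there is $d$, independent of $k$, such that $\|E_\nu Jf\|\leq\eta\|f\|$ for every $f\in L^2(\S^5)$ orthogonal to $\cP_d$.
\end{lemma}

\begin{proof}
Let $\kappa(y,y')$ be the kernel of $E_\nu$ on $\S^2$, which is bounded and $K$-invariant. By (\ref{adjoint}),
\[
(J^*E_\nu Jf)(ge_0)=\int_{\S^2}\kappa(e_0,y)\int_Hf(gh'y)\,dh'\,dy.
\]
The space $\cH^{p,q}$ contains a unique function $\omega_{p,q}$ which depends only on $Z_0$ and has $\omega_{p,q}(e_0)=1$. It is the normalized reproducing kernel, so $|\omega_{p,q}|\leq1$ and $\|\omega_{p,q}\|^2=1/\dim\cH^{p,q}$ (see [R], Chapter 12). For $f\in\cH^{p,q}$ the inner integral above is $f(ge_0)\omega_{p,q}(y)$. Hence $J^*E_\nu J$ acts on $\cH^{p,q}$ as the scalar
\[
\int_{\S^2}\kappa(e_0,y)\,\omega_{p,q}(y)\,dy.
\]
By bihomogeneity, $|\omega_{p,q}|$ is a function of $|Z_0|$. The distributions of $|Z_0|$ on $\S^5$ and on $\S^2$ both have positive densities on $(0,1)$. As $\|\omega_{p,q}\|\to0$ when $p+q\to\infty$, the functions $\omega_{p,q}$ tend to $0$ in measure on $\S^2$. By bounded convergence the scalars tend to $0$, and this proves the lemma.
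\end{proof}

Let $\hbox{pr}_d$ be the orthogonal projection of $L^2(S)$ on the functions $P\circ F$, $P\in\cP_d$. It commutes with $\Z_6$. For a polynomial $P$, the symbol $\|P\|$ denotes its norm in $L^2(\S^5)$.

\begin{proposition}\label{homog}
\
\begin{enumerate}
\item For fixed $d$, all $P\in\cP_d$ and all $u\in W^{1,2}(S)$,
\[
\int_SP^2=(1+o(1))\|P\|^2,\qquad\int_S\langle\nabla u,\nabla P\rangle=\int_Su\,\cL P+o(1)\|u\|_{1,2}\|P\|.
\]
\item For every $\eta>0$ there is $d$ such that, for all large $k$ and all $u\in W^{1,2}(S)$,
\[
\|u-\hbox{\rm pr}_du\|\leq\eta\|u\|_{1,2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the piece $x$ and a point $g$ with $\psi_x(g)>0$. Outside the discs of radius $4r_0$ centered at the poles, $F$ differs from $y\mapsto gy$ by $o(1)$ in the $C^1$ norm. These discs, and the corresponding parts of the piece, have total area at most $CDr_0^2=o(1)$. In particular
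\begin{equation}\label{area}
\Area(S)=(4\pi+o(1))|X|.
\end{equation}
By the embedding $W^{1,2}(\S^2)\subset L^4(\S^2)$ on each sphere and (\ref{ext}), the discs contribute $o(1)\|u\|_{1,2}^2$ to $\|u\|^2$ and to $\|U\|^2$. The functions $P$ and $JP$ and their gradients are bounded pointwise by $C_d\|P\|$. It follows that
\begin{align}
\|u-P\circ F\|&=\|U-JP\|+o(1)(\|u\|_{1,2}+\|P\|),\label{c1}\\
\int_SuP&=\int_\Omega U\,JP+o(1)\|u\|_{1,2}\|P\|,\label{c2}\\
\int_S\langle\nabla u,\nabla P\rangle&=\int_\Omega\langle\nabla U,\nabla JP\rangle+o(1)\|u\|_{1,2}\|P\|.\label{c3}
\end{align}
The first formula in (1) is (\ref{c1}) with $u=0$.

As $g\S^2$ is totally geodesic, $\Delta JP$ is the trace of the Hessian of $P$ on the tangent plane of $g\S^2$ at $gy$. In (\ref{adjoint}) this trace is averaged over $H$, which is transitive on the unit vectors of the $4$-dimensional horizontal space at $e_0$. So $J^*\Delta JP=-\cL P$. Using Lemma \ref{random}, up to an error $o(1)\|u\|_{1,2}\|P\|$ we have
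\[
\int_\Omega\langle\nabla U,\nabla JP\rangle=-\int_\Omega U\,\Delta JP\approx-\int_\Omega(JJ^*U)\,\Delta JP=\int_\Omega U\,J\cL P.
\]
With (\ref{c2}) and (\ref{c3}), this proves (1).

To prove (2), given $\eta'>0$ take $\nu\geq1/\eta'$, and then take $d$ as in Lemma \ref{compact} for $\nu$ and $\eta'$. Write $J^*U=P+f$, with $P\in\cP_d$ and $f$ orthogonal to $\cP_d$. Then
\[
\|f\|^2=\int_\Omega U\,Jf\leq\|U\|\,\|E_\nu Jf\|+\|U-E_\nu U\|\,\|f\|\leq2\eta'\|U\|_{1,2}\|f\|.
\]
By Lemma \ref{random}, $\|U-JP\|\leq(2\eta'+o(1))\|U\|_{1,2}$. As $\|P\|\leq\|U\|$, part (2) follows from (\ref{ext}) and (\ref{c1}) if $\eta'$ is small enough.
\end{proof}

\begin{corollary}\label{spec}
\
\begin{enumerate}
\item The immersions $F:S\rightarrow\S^5$ satisfy (1) and (2) of Theorem \ref{leg}. In particular $S$ is connected for large $k$.
\item For large $k$, every $\Z_6$-invariant $u\in W^{1,2}(S)$ which is orthogonal to $\cV$ in $L^2(S)$ satisfies $\|\nabla u\|^2\geq11\|u\|^2$.
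\item For every $\eta>0$ there is $C_\eta$ such that, for all large $k$ and all $u\in W^{1,2}(S)$,
\begin{equation}\label{interp}
\|u\|\leq\eta\|u\|_{1,2}+C_\eta\|u\|_1.
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
The areas tend to infinity by (\ref{area}). Polarizing the first formula of Proposition \ref{homog}(1), we get $\int_SP\to\int_{\S^5}P$ for every polynomial $P$, and this is the equidistribution.

Given $\Lambda>12$, choose $d$ so that $\cP_d$ contains the real eigenfunctions of $\cL$ with eigenvalue at most $\Lambda$, and so that $\|\nabla v\|^2\geq\Lambda\|v\|^2$ whenever $\hbox{pr}_dv=0$ and $k$ is large. This is possible by Proposition \ref{homog}(2). If $u=P+v$ with $P\in\cP_d$ and $\hbox{pr}_dv=0$, Proposition \ref{homog}(1) gives
\begin{align*}
\|u\|^2&=(1+o(1))\|P\|^2+\|v\|^2,\\
\|\nabla u\|^2&=\int_{\S^5}P\,\cL P+\|\nabla v\|^2+o(1)(\|P\|^2+\|\nabla v\|^2).
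\end{align*}
If $u$ is $\Gamma$-invariant, so are $P$ and $v$. By the min-max principle, $\lambda_j(S/\Gamma)\to\mu_j(\Gamma)$ whenever $\mu_j(\Gamma)<\Lambda$. As $\Lambda$ is arbitrary, this proves (1); connectedness follows from $\lambda_1(S)\to2$.

If $u$ is as in (2), then $P$ is $\Z_6$-invariant and orthogonal to $\cV$ in $L^2(S)$. So its projection on $\cV$ in $L^2(\S^5)$ has norm $o(1)\|P\|$. By (\ref{lists}), $\int_{\S^5}P\,\cL P\geq(12-o(1))\|P\|^2$, and (2) follows.

For (3), take $d$ as in Proposition \ref{homog}(2). By Proposition \ref{homog}(1), $\|\hbox{pr}_du\|_\infty\leq C_d\|\hbox{pr}_du\|$. Hence $\|\hbox{pr}_du\|^2=\int_Su\,\hbox{pr}_du\leq C_d\|u\|_1\|\hbox{pr}_du\|$, and (\ref{interp}) follows.
\end{proof}

\begin{remark}
Part (2) is the place where nonorientability enters. The cubic polynomials in $\cH^{3,0}\oplus\cH^{0,3}$ are $\Z_3$-invariant eigenfunctions of $\cL$ with eigenvalue $6$. They are eliminated by the antipodal map, which reverses the orientation of $S$.
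\end{remark}

\section{Perturbation to special Legendrian surfaces}

We now solve $\theta_u=\hbox{constant}$. For $s\in S$ let $\mathbb B_s$ be the ball of radius $c_0\rho(s)$ centered at $s$, with the rescaled metric $\rho(s)^{-2}\langle,\rangle$. We use the norms
\[
[u]_2=\sup_{s\in S}\|u\|_{C^{2,1/2}(\mathbb B_s)},\qquad[f]_0=\sup_{s\in S}\rho(s)^2\|f\|_{C^{0,1/2}(\mathbb B_s)}.
\]
Proposition \ref{error} gives $[\theta]_0\leq C\e^{13/6}$.

On $\mathbb B_s$ put $\hat u=u/\rho(s)^2$ and, in terms of components in orthonormal frames, $\hat\xi=\xi/\rho(s)$ and $\hat B=\rho(s)B$. If $\hat\nabla$ and $\hat\Delta$ refer to the rescaled metric, (\ref{xi}) and (\ref{phase}) become
\begin{gather*}
\hat\xi-\tfrac12\hat B(\hat\xi,\hat\xi)=(1+\rho(s)^2|\hat\xi|^2)\hat\nabla\hat u,\\
Q(u)=\arg\det(I-\hat B_{\hat\xi}-\rho(s)^2\hat\xi\otimes\hat\xi+i\hat\nabla\hat\xi)-\hat\Delta\hat u.
\end{gather*}
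All the coefficients are uniformly bounded, together with their derivatives. So $Q(u)$ is a uniformly smooth function of the point and of $(\hat\nabla\hat u,\hat\nabla^2\hat u)$ near $(0,0)$, where it vanishes to second order. As $\rho\geq\e$, there is $c_1>0$ such that for $[u]_2,[v]_2\leq c_1\e^2$ the immersions $F_u$ and $F_v$ are defined and
\begin{equation}\label{quad}
[Q(u)-Q(v)]_0\leq C\e^{-2}([u]_2+[v]_2)[u-v]_2.
\end{equation}

The spectral gap gives an $L^2$ estimate for $\Delta+6$. This is not enough, because the area of $S$ is a large power of $1/\e$. We improve it by a finite Moser iteration, in which (\ref{interp}) replaces the Sobolev inequality.

\begin{proposition}\label{linear}
Let $k$ be large. For every $\Z_6$-invariant $f\in C^{0,1/2}(S)$ there is a unique $\Z_6$-invariant function $u=\mathcal Gf\in C^{2,1/2}(S)$, orthogonal to $\cV$ in $L^2(S)$, such that $(\Delta+6)u-f\in\cV$. Moreover
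\[
[\mathcal Gf]_2\leq\e^{-1/20}[f]_0.
\]
\end{proposition}

\begin{proof}
Let $\Theta=\e^{-1/100}$. We first observe that, for large $k$,
\begin{equation}\label{hardy}
\int_S\rho^{-2}\phi^2\leq\Theta\|\phi\|_{1,2}^2\qquad\hbox{for all }\phi\in W^{1,2}(S).
\end{equation}
Indeed, on each piece $\rho^{-2}$ is at most $C$ times the sum, over its at most $8(D+1)$ poles, of the functions $(r+\e)^{-2}$, where $r$ is the distance to the pole. For $q>1$ each of these has norm at most $C_q\e^{-2+2/q}$ in $L^q(\S^2)$. Taking $q$ close to $1$, we get (\ref{hardy}) from H\"older's inequality, the Sobolev inequality on $\S^2$ and (\ref{ext}). In particular $\int_S\rho^{-2}\leq\Theta$, and so
\begin{equation}\label{dual}
\Big|\int_Sf\phi\Big|\leq\Theta[f]_0\|\phi\|_{1,2}.
\end{equation}

By Corollary \ref{spec}(2), the form $\|\nabla u\|^2-6\|u\|^2$ is uniformly coercive on the invariant functions orthogonal to $\cV$. The Lax--Milgram theorem and elliptic regularity give a unique $u$ in this space such that
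\begin{equation}\label{eq}
(\Delta+6)u=f+v,\qquad v\in\cV.
\end{equation}
Assume that $[f]_0=1$. By (\ref{dual}), $\|u\|_{1,2}\leq C\Theta$. By Proposition \ref{homog}(1), $|v|$ and $|\nabla v|$ are bounded pointwise by $C\|v\|$. Multiplying (\ref{eq}) by $v$ and integrating, we then get $\|v\|\leq C\Theta$. Hence $[f+v]_0\leq C\Theta$.

Fix $p\geq4$ and put $\phi=|u|^{p/2}$. We multiply (\ref{eq}) by $|u|^{p-2}u$ and use H\"older's inequality and (\ref{hardy}):
\[
\frac{4(p-1)}{p^2}\|\nabla\phi\|^2\leq6\|\phi\|^2+C\Theta\int_S\rho^{-2}|u|^{p-1}\leq6\|\phi\|^2+C\Theta^2\|\phi\|_{1,2}^{2(p-1)/p}.
\]
By Young's inequality, $\|\phi\|_{1,2}^2\leq C_p(\|\phi\|^2+\Theta^{2p})$. Now (\ref{interp}), with $\eta$ small depending only on $p$, gives $\|\phi\|_{1,2}^2\leq C_p'(\|\phi\|_1^2+\Theta^{2p})$ for large $k$. Therefore
\[
\|u\|_p\leq C_p''(\|u\|_{p/2}+\Theta^2).
\]
Using this for $p=4,8,\dots,1024$, we obtain $\|u\|_{1024}\leq C\Theta^2$.

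In the induced metric each ball $\mathbb B_s$ has area at least $\e^2/C$, while $\Area(S)\leq C\e^{-25}$. So the mean of $|u|^{1024}$ on $\mathbb B_s$ is at most $C\e^{-27}\Theta^{2048}$. The interior estimates for (\ref{eq}) on the rescaled balls give first $\sup|u|\leq C\e^{-27/1024}\Theta^2$, and then
\[
[u]_2\leq C(\sup|u|+[f+v]_0)\leq C\e^{-27/1024}\Theta^2.
\]
As $27/1024+1/50<1/20$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leg}]
Consider the map $u\mapsto-\mathcal G(\theta+Q(u))$ on the set of $\Z_6$-invariant functions with $[u]_2\leq\e^{2+1/10}$. By Propositions \ref{error} and \ref{linear} and by (\ref{quad}), for large $k$ its values have norm at most
\[
C\e^{-1/20}(\e^{2+1/6}+\e^{2+1/5})\leq\e^{2+1/10},
\]
and its Lipschitz constant is at most $C\e^{1/20}<1$. So it has a fixed point $u$. The Legendrian immersion $F_u$ is $\Z_6$-equivariant and, by (\ref{Q}), its phase is
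\[
\theta_u=\alpha+f_A\circ F
\]
for a constant $\alpha$ and a traceless Hermitian matrix $A$. This is a second order elliptic equation for $u$ with smooth coefficients, so $u$ is smooth. By (\ref{dW}),
\begin{equation}\label{close}
|F_u-F|+|dF_u-dF|\leq C\e^{1/10},
\end{equation}
where the differentials are measured in the metric induced by $F$.

We apply (\ref{balance}) to the immersion $F_u$ and the matrix $A$. It says that $d(f_A\circ F)$ and $d(f_A\circ F_u)$ are $L^2$-orthogonal in the metric induced by $F_u$. By (\ref{close}) and Proposition \ref{homog}(1), their normalized $L^2$ product is $(6+o(1))\int_{\S^5}f_A^2$. Hence $A=0$ for large $k$. Therefore $F_k=e^{-i\alpha/3}F_u$ is an equivariant special Legendrian immersion of $S_k=S$.

By (\ref{close}), $F_k-F$ tends uniformly to $0$, and the ratio between the metrics induced by $F_k$ and by $F$ tends uniformly to $1$. By the min-max principle, so do the ratios between their positive eigenvalues on each quotient $S/\Gamma$. Hence the properties in Corollary \ref{spec}(1) pass from $F$ to $F_k$. This finishes the proof.
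\end{proof}

\end{document}
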